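\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\T}{\mathbf T^\dagger}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
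\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Simple central zeros in twisted Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the average of complex central values and central derivatives over the specializations of a Hida family, valid for almost all quadratic twists of the family. We deduce that almost every twist with root number $-1$ has many specializations of analytic rank one in any prescribed even weight, and many of higher weight and trivial character. No conjecture on height pairings is assumed. We also obtain Greenberg's conjecture on generic ranks, in sign $+1$ and in weight two, for almost all twists, with applications to Selmer groups and big Heegner points.
\end{abstract}

\maketitle

\section{Introduction}

The arithmetic applications of big Heegner points in \cite{Howard-Inv,LV,LMW} depend on the order of vanishing of complex $L$-functions along a Hida family. Greenberg \cite{Gr94} conjectured that, with finitely many exceptions, this order is $0$ or $1$ according to the root number. The purpose of this paper is to study the problem by averaging the complex $L$-functions over the family itself.

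The least accessible case is that of root number $-1$ and weight $k>2$. There the central derivative is the Beilinson--Bloch height of a Heegner cycle \cite{Zhang}. The height pairing is not known to be non-degenerate, so the non-triviality of a big Heegner point gives no information on the derivative. For the propagation of analytic rank one to higher weights see Vigni \cite{Vigni}; as far as we know, all results of that kind rest on conjectural properties of cycles or heights.

Let $\mathbf f$ be a primitive Hida family of tame level $N$ and trivial tame character, with coefficient ring $\I$. For an arithmetic morphism $\nu$ of even weight $k_\nu$, let $f_\nu^\dagger$ be the self-dual twist of the specialization at $\nu$. Let $D$ run over the fundamental discriminants prime to $2Np$, and let $w_D$ be the generic root number of $\mathbf f\otimes\chi_D$ (see Section \ref{sec:notation}). Our main result (Theorem \ref{thm:simple}) gives an absolute constant $\eta>0$ such that
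\begin{equation}\label{intro1}
L'(f_\nu^\dagger\otimes\chi_D,k_\nu/2)>0\quad\text{for at least $|D|^\eta$ morphisms $\nu$,}
\end{equation}
for all but $O(X/(\log X)^{2-\eps})$ of the $|D|\le X$ with $w_D=-1$. We may require either that these $\nu$ have any prescribed even weight, or that they have trivial character and distinct weights greater than $2$. The exceptional set is small enough for \eqref{intro1} to hold for almost all prime discriminants as well.

The method also treats central values. Together with results of Howard \cite{Howard-MA}, it has the following applications when the residual representation satisfies Assumption \ref{ass}. Let $\T$ be the self-dual twist of the big Galois representation. For all but $O(X/(\log X)^{1-\eps})$ of the $|D|\le X$, Greenberg's conjecture holds for $\mathbf f\otimes\chi_D$ in all even weights if $w_D=1$ and in weight two if $w_D=-1$, and (Theorem \ref{thm:generic})
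\begin{equation}\label{intro2}
\rank_\I\widetilde H^1_f(\Q,\T\otimes\chi_D)=\frac{1-w_D}2 .
\end{equation}
After replacing $\mathbf f$ by any of these twists, we have (Corollary \ref{cor:K})
\begin{equation}\label{intro3}
\rank_\I\widetilde H^1_f(K,\T)=1
\end{equation}
for almost all imaginary quadratic fields $K$, of discriminant prime to $2Np$, that satisfy the generalized Heegner hypothesis. Under the classical Heegner hypothesis, Howard's big Heegner point over $K$ is non-torsion for almost all such $K$. Equality \eqref{intro3} is asserted in \cite[\S6.4]{LMW} for every $K$ considered there, when the generic root number is $+1$. As far as we can see, that argument concerns the class over the whole anticyclotomic tower and does not exclude vanishing at the trivial character. We do not use it.

We recall some related work. For CM families, generic non-vanishing goes back to Greenberg \cite{Gr83} and Rohrlich \cite{Rohrlich}. For a single general newform, the results of Ono--Skinner \cite{OS}, Li \cite{Li} and Kumar--Mallesham--Sharma--Singh \cite{KMSS} produce about $X/\log X$ twists of minimal analytic rank. For a family through an elliptic curve, a density one version of \eqref{intro2} can be approached through Smith's theorem \cite{Smith} and a $2$-converse theorem; this says nothing on derivatives in higher weight. Xue \cite{Xue}, building on work of Jin, proves non-vanishing of central values for almost all level one eigenforms of large weight, and for all of them for special $D$. A density statement of that type does not detect a Hida family, which has boundedly many members of level $N$ in each weight.

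The proof starts from a count. A Hida family has about $Q$ members of analytic conductor about $Q^2$ if either the weight or the wild character varies, and about $Q\log Q$ if both vary. We take $Q$ slightly smaller than $X$ and average over $M$ members. Large sieve inequalities then bound the long part of the approximate functional equation by about $(Q/M)^{1/2}$ in mean square over $D$. The short part is about $1$ for central values and about $\log X$ for derivatives. Only a power of $\log X$ is saved, so the usual factor $X^\eps$ in the spectral and quadratic large sieves cannot be afforded. In Section \ref{sec:sieve} we reduce it to a power of $\log\log X$ in the ranges we need.

We finally say what is not proved. The method gives nothing for an individual $D$. It only reaches specializations of conductor bounded in terms of $D$, so in sign $-1$ and weight greater than $2$ it falls short of Greenberg's conjecture: it produces $|D|^\eta$ simple zeros, not infinitely many.

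\section{Notation and assumptions}\label{sec:notation}

Fix $N\ge1$, a prime $p\nmid6N$, and embeddings of $\overline\Q$ in $\mathbb C$ and $\overline\Q_p$.

\subsection{Hida families}\label{sec:Hida}
Let $\mathbf f\in\I[[q]]$ be a primitive ordinary cuspidal family of tame level $N$ and trivial tame character. Thus $\I$ is a domain, finite over $\Z_p[[1+p\Z_p]]$, and there is an integer $i$ such that the specialization $f_\nu$ at an arithmetic morphism of signature $(k,\psi)$ has character $\psi\omega^{2i-k}$, where $\omega$ is the Teichm\"uller character. We only consider even $k$. Let $f_\nu^\dagger$ be the newform attached to $f_\nu\otimes\psi^{-1/2}\omega^{k/2-i}$; it has trivial character. We use the following standard facts (see \cite[\S2]{Howard-Inv} and \cite[\S12.7]{Nekovar}).
\begin{itemize}
\item Every signature occurs. If $\psi\neq1$ has conductor $p^n$, then $f_\nu^\dagger$ has level $Np^{2n}$, and its local component at $p$ determines the set $\{\psi,\psi^{-1}\}$.
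\item If $\psi=1$, $k>2$ and $k\equiv2i\bmod 2(p-1)$, then $f_\nu$ has trivial character and $f_\nu^\dagger$ has level $N$.
\item All these forms have the same root number $w$, the \emph{generic root number}.
\end{itemize}
For a fundamental discriminant $D$ prime to $2Np$, the family $\mathbf f\otimes\chi_D$ has tame level $ND^2$ and generic root number $w_D=w\chi_D(-N)$.

The following assumption is used only in \S\ref{sec:generic} and \S\ref{sec:Heegner}. It is stable under twisting by $\chi_D$.

\begin{assumption}\label{ass}
The residual representation of $\mathrm{Gal}(\overline\Q/\Q)$ attached to $\mathbf f$ is absolutely irreducible and $p$-distinguished.
\end{assumption}

We then write $\T$ for the critical twist of the big Galois representation, $V_\nu^\dagger$ for its specialization at $\nu$, $\widetilde H^1_f$ for Nekov\'a\v r's Selmer groups and $H^1_f$ for those of Bloch--Kato.

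\subsection{Analytic conventions}
A newform $f$ with trivial character has weight $k_f$, level $N_f$ and Fourier coefficients $\lambda_f(n)n^{(k_f-1)/2}$. By Deligne's theorem $|\lambda_f(n)|\le\tau(n)$, the number of divisors of $n$. From now on $\omega(n)$ is the number of prime factors of $n$, the letter $\ell$ denotes a prime, and $n\sim x$ means $x<n\le 2x$.

Fix $0<\eta\le1/300$. For large $X$ put
\[
Q=X^{1-2\eta},\qquad \cL=\log\log X,\qquad z=\exp(\cL^3).
\]
An integer is \emph{smooth} if all its prime factors are at most $z$, and \emph{rough} if they all exceed $z$. Let $\cD(X)$ be the set of fundamental discriminants $D$ prime to $2Np$ with $|D|\sim X$, and set
\[
\|F\|^2=\frac1X\sum_{D\in\cD(X)}|F(D)|^2 .
\]
Implied constants may depend on $N,p,\eta,\eps$ and the constant $c$ below. The letter $C$ denotes a constant which may change at each occurrence. A quantity is \emph{negligible} if it is $O_A((\log X)^{-A})$ for every $A$.

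\begin{definition}\label{def:adm}
Fix $c>0$ and $j\in\{0,1\}$. A set $\cF$ of newforms with trivial character and common root number $w$ is \emph{admissible of type $j$} if:
\begin{enumerate}
\item each $f\in\cF$ has level $Np^{2n_f}$, with $Q/p\le k_fp^{n_f}\le Q$;
\item $(\max_f k_f)(\max_f p^{n_f})\le QX^{\eta/2}$;
\item $\#\cF\ge c\,Q(\log X)^{1-j}$.
\end{enumerate}
\end{definition}

\subsection{Adjoint $L$-functions}
We call $f$ \emph{good} if
\begin{equation}\label{good}
\Bigl|\sum_{\ell>z}\frac{\lambda_f(\ell^2)}{\ell^{1+s}}\Bigr|\le\exp(-\cL^{5/4})
\qquad(0<\re s\le1,\ |\im s|\le2\log X).
\end{equation}
Let $r_f=\lim_{x\to\infty}x^{-1}\sum_{n\le x}\lambda_f(n)^2$ be the Rankin--Selberg residue. Since $\lambda_f(\ell)^2-1=\lambda_f(\ell^2)\le3$ for $\ell\nmid Np$, a good form in an admissible set satisfies
\begin{equation}\label{rf}
r_f\ll(\log z)^3=\cL^9 .
\end{equation}

\begin{lemma}\label{lem:good}
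All but $O(X^{1/2})$ elements of an admissible set are good.
\end{lemma}

\begin{proof}
By \cite{GJ}, $\ad f$ is cuspidal on $\mathrm{GL}_3$, or is the sum of a cuspidal representation of $\mathrm{GL}_2$ and a quadratic character unramified outside $Np$. There are finitely many such characters. By the prime number theorem in progressions and partial summation, each contributes $O(\exp(-\cL^{4/3}))$ to \eqref{good}.

The other constituent $\pi$ has analytic conductor at most $X^{10}$. It determines $f$ up to $O(1)$ choices, because $\ad f$ determines $f$ up to twist \cite[Theorem 4.1.2]{Ram}. We use the density theorem of \cite{BTZ}: the $L$-functions of the cuspidal representations of $\mathrm{GL}_n$ over $\Q$ with finite order central character and analytic conductor at most $Y$ have altogether $O((YT)^{c_n(1-\sigma)})$ zeros with $\re s\ge\sigma$ and $|\im s|\le T$. Hence, for a small absolute $\delta>0$ and all but $O(X^{1/2})$ of the $\pi$, the function $L(s,\pi)$ has no zero with $\re s\ge1-\delta$ and $|\im s|\le X$.

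For such $\pi$, the Borel--Carath\'eodory inequality gives $\log L(s,\pi)\ll\log X$ for $\re s\ge1-\delta/2$ and $|\im s|\le X/2$. Perron's formula for $\log L$ then bounds the contribution of $\pi$ to \eqref{good} by $O(z^{-\delta/4})$.
\end{proof}

\section{Large sieve inequalities}\label{sec:sieve}

\subsection{Hecke eigenvalues}
The next inequality is a form of the large sieve of Deshouillers--Iwaniec \cite{DI} with no factor $x^\eps$. The proof combines Iwaniec's method of counting the overlaps of a thickened horocycle with test vectors in the Kirillov model, as used for instance in \cite{MV}.

\begin{proposition}\label{prop:spectral}
Let $R=Np^{2n}$, and let $f$ run over newforms with trivial character, level dividing $R$ and weight at most $\kappa$. For $x\ge1/2$ and complex numbers $c_f$,
\[
\sum_{m\sim x}\Bigl|\sum_fc_f\lambda_f(m)\Bigr|^2\ll(x+\kappa^2R)\sum_f r_f|c_f|^2 .
\]
\end{proposition}

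\begin{proof}
Let $G=\mathrm{SL}_2(\R)$ and $\Gamma=\Gamma_0(R)$. Write $n(t)$ and $\bar n(u)$ for the upper and lower unipotent matrices, and $a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$. Fix a real $W\in C_c^\infty(\R_{>0})$ equal to $1$ on $[1,2]$. The discrete series generated by $f$ contains a smooth vector $\phi_f$ with Kirillov function $W$, so that
\[
\phi_f(n(t)a(y))=\sum_{m\ge1}\lambda_f(m)m^{-1/2}W(my)e^{2\pi imt}.
\]
For the probability measure on $\Gamma\backslash G$, its squared norm is $r_f\int|W|^2dy/y$. This follows on integrating $|\phi_f|^2$ over $t$ and letting $y\to0$.

The standard basis $\mathsf e,\mathsf h,\mathsf f$ of $\mathfrak{sl}_2$ acts on Kirillov functions by
\[
\mathsf e=2\pi iy,\qquad \mathsf h=2\theta,\qquad
\mathsf f=(2\pi iy)^{-1}\Bigl(\tfrac{k_f}2\bigl(\tfrac{k_f}2-1\bigr)-\theta^2+\theta\Bigr),
\]
where $\theta=y\,d/dy$. Put $\phi=\sum c_f\phi_f$, and let $\partial$ run over the products of at most two factors from $\{\mathsf h,\kappa^{-2}\mathsf f\}$. Distinct newforms generate orthogonal subspaces, so each $\partial\phi$ has squared norm $O(\sum r_f|c_f|^2)$.

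Sobolev's inequality on a rectangle gives
\[
|\phi(g)|^2\ll\kappa^2\sum_\partial\int_0^1\!\!\int_0^{\kappa^{-2}}|\partial\phi(g\,a(e^s)\bar n(u))|^2\,du\,ds .
\]
Take $g=n(t)a(1/x)$ and integrate over $0\le t<1$. Haar measure in the coordinates $n(t)a(y)\bar n(u)$ is $y^{-2}dt\,dy\,du$. By Parseval's identity, the sum to be estimated is therefore
\begin{equation}\label{thick}
\ll\kappa^2\sum_\partial\int_\Omega|\partial\phi|^2dg,\qquad
\Omega=\{n(t)a(y)\bar n(u):0\le t<1,\ 1\le xy\le e,\ 0\le u\le\kappa^{-2}\}.
\end{equation}

The bottom rows of elements of $\Omega$ lie in a triangle of area $x/2\kappa^2$ with a vertex at the origin. For fixed $g$, an element $\gamma\in\Gamma$ with $\gamma g\in\Omega$ is determined by the bottom row of $\gamma g$. These rows are pairwise non-proportional vectors in the lattice $(R\Z\times\Z)g$, of covolume $R$. Order them by angle. Consecutive ones span, with the origin, non-overlapping triangles of area at least $R/2$. So $\Omega\to\Gamma\backslash G$ has fibres of size at most $1+x/\kappa^2R$. As $\Gamma\backslash G$ has volume $O(R)$, the result follows from \eqref{thick}.
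\end{proof}

\begin{lemma}\label{lem:coeff}
Let $\cF$ be an admissible set of $M$ good forms, let $|c_f|\le1$, and put $a(m)=M^{-1}\sum_{f\in\cF}c_f\lambda_f(m)$.
\begin{enumerate}
\item For $x\ge1$ we have $\sum_{m\sim x}|a(m)|^2\ll\cL^9(x+X^{2-3\eta})/M$.
\item Let $z\le x\le X$, and let $\mathcal V$ be a set of square-free integers $m\sim x$ prime to $2Np$. If $x\ge X^{1/20}$, or if all elements of $\mathcal V$ are rough, then $\sum_{m\in\mathcal V}|a(m)|^2\ll x^{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition \ref{prop:spectral} and \eqref{rf}, since we may take $\kappa^2R\ll Q^2X^\eta=X^{2-3\eta}$. Summing the proposition dyadically and dualizing, we also get
\begin{equation}\label{dual}
\sum_{f\in\cF}\Bigl|\sum_{n\le Y}\gamma_n\lambda_f(n)\Bigr|^2\ll\cL^9\,Y\sum_n|\gamma_n|^2\qquad(Y\ge X^2).
\end{equation}

For (2), let $S=\sum_{\mathcal V}|a(m)|^2$ and $P(f)=\sum_{\mathcal V}\overline{a(m)}\lambda_f(m)$, so that $S=M^{-1}\sum c_fP(f)$. Put $r=\lceil2\log X/\log x\rceil$; then $X^2\le x^r\le X^3$. The Hecke relations give $P(f)^r=\sum_{n\le(2x)^r}\gamma_n\lambda_f(n)$ with $\gamma_n$ independent of $f$.

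The polynomials expressing $\lambda_f(\ell^e)$ in terms of $\lambda_f(\ell)$ are orthonormal for the semicircle law on $[-2,2]$. Hence $\sum|\gamma_n|^2$ is the $2r$-th absolute moment of $\sum_{\mathcal V}\overline{a(m)}\prod_{\ell\mid m}\xi_\ell$, for independent semicircular variables $\xi_\ell$. This moment does not decrease if we replace the coefficients by their absolute values and each $\xi_\ell$ by twice a random sign. Bonami's inequality \cite{Bonami} for random signs therefore gives
\[
\sum_n|\gamma_n|^2\le\Bigl(\sum_{\mathcal V}(4(2r-1))^{\omega(m)}|a(m)|^2\Bigr)^r\le(BS)^r,\qquad B=\max_{\mathcal V}(8r)^{\omega(m)} .
\]
By H\"older's inequality and \eqref{dual}, $S^{2r}\le X^{-9/10}(2xBS)^r$, whence $S\le2Bx^{7/10}$. Finally $B=x^{o(1)}$. Indeed $r\le40$ in the first case, while $\omega(m)\le\log(2x)/\cL^3$ and $8r\le\log X$ in the second.
\end{proof}

\subsection{Quadratic characters}
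For $D\in\cD(X)$ and odd $m>0$ we have $\chi_D(m)=\leg Dm=\leg m{|D|}$. Let $(\gamma_m)$ be supported on odd square-free $m\le2y$. The classical large sieve \cite[Theorem 7.13]{IK} and Heath-Brown's theorem \cite[Theorem 1]{HB} give, respectively,
\begin{align}
\Bigl\|\sum_m\gamma_m\chi_D(m)\Bigr\|^2&\ll\sum_m|\gamma_m|^2\qquad\text{if }y\le X^{1/2},\label{classical}\\
\Bigl\|\sum_m\gamma_m\chi_D(m)\Bigr\|^2&\ll(Xy)^\eps\Bigl(1+\frac yX\Bigr)\sum_m|\gamma_m|^2.\label{HB}
\end{align}
We sharpen \eqref{HB} for long sums. The majorant and the cancellation of main terms in Step 1 below are Heath-Brown's ideas.

\begin{proposition}\label{prop:quadratic}
Let $y\ge X^{2-1/100}$, and let $(b_d)$ be supported on odd square-free $d\sim X$. Then
\[
\sum_{m\sim y}\mu(m)^2\Bigl|\sum_db_d\leg md\Bigr|^2\ll\cL^4\,y\sum_d|b_d|^2 .
\]
\end{proposition}

\begin{proof}
For $y\ge X^2$ this is the classical large sieve. So suppose that $H=X^2/y$ lies in $[1,X^{1/100}]$, and put $K=X^{1/50}$. We may assume that all $d$ lie in one class modulo $8$. Fix a non-negative $W\in C_c^\infty(\R_{>0})$ equal to $1$ on $[1,2]$, with Mellin transform $\widetilde W$. The sum is at most $\sum b_d\overline{b_{d'}}\,T(d,d')$, where
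\[
T(d,d')=\sum_{h>K}\mu(h)^2\sum_{v\ge1}\chi(hv^2)W(hv^2/y),\qquad\chi=\leg{\cdot}{dd'}.
\]
The diagonal terms satisfy $T(d,d)\ll y$.

\emph{Step 1: the functional equation.} Let $d\ne d'$, $g=(d,d')$ and $q=dd'/g^2$. Then $q\equiv1\bmod8$, and $\chi^*=\leg\cdot q$ is even, primitive and non-trivial. Write $\zeta_*$ for the zeta function without the Euler factors at $dd'$, and put $P(s)=\sum_{h\le K}\mu(h)^2\chi(h)h^{-s}$. Then
\begin{equation}\label{mellin}
T(d,d')=\frac1{2\pi i}\int_{(2)}\widetilde W(s)y^s\bigl(L(s,\chi)-\zeta_*(2s)P(s)\bigr)ds .
\end{equation}
We have $L(s,\chi)=\gamma(s)q^{1/2-s}\epsilon(s)L(1-s,\chi)$, where
\[
\gamma(s)=\pi^{s-1/2}\frac{\Gamma((1-s)/2)}{\Gamma(s/2)},\qquad
\epsilon(s)=\prod_{\ell\mid g}\frac{1-\chi^*(\ell)\ell^{-s}}{1-\chi^*(\ell)\ell^{s-1}} .
\]
Both factors are holomorphic for $\re s<1$ and equal $1$ at $s=1/2$.

Move the first term of \eqref{mellin} to $\re s=-200$. Replacing $L(1-s,\chi)$ there by $\zeta_*(2-2s)P(1-s)$ costs $O(X^2(H/K)^{200})=O(1)$, because $qg\le4X^2$. Now move this term to $\re s=3/4$, and move the second term of \eqref{mellin} to $\re s=0$, where it is $O(KX^\eps)$. Each shift crosses a pole at $s=1/2$. The two contributions are
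\[
\pm\tfrac12\,\widetilde W(\tfrac12)\,y^{1/2}P(\tfrac12)\prod_{\ell\mid dd'}(1-\ell^{-1}),
\]
with opposite signs, and they cancel. Setting $u=1-s$ and $\Phi(u)=\widetilde W(1-u)\gamma(1-u)\zeta(2u)$, we obtain
\begin{equation}\label{dualT}
T(d,d')=\frac yX\cdot\frac1{2\pi i}\int_{(1/4)}\Phi(u)H^u\Bigl(\frac{dd'}{X^2}\Bigr)^{u-1/2}P(u)\prod_\ell\kappa_\ell(u)\,du+O(X^{1/40}).
\end{equation}
Here $\kappa_\ell=1$ for $\ell\nmid dd'$, $\kappa_\ell=1-\ell^{-2u}$ for $\ell\mid q$, and
\[
\kappa_\ell=(\ell-1)\ell^{-2u}+\chi^*(\ell)(\ell^{1-3u}-\ell^{-u})\qquad\text{for }\ell\mid g .
\]
The error in \eqref{dualT} contributes $O(X^{41/40}\sum|b_d|^2)$, which is acceptable.

\emph{Step 2: separating $d$ from $d'$.} For an odd prime $\ell$, define functions on $\Z/\ell^2\Z$ by
\[
\delta_\ell(d)=\mathbf 1_{\ell\mid d},\qquad\rho_\ell=\ell^{1/2}(\delta_\ell-\ell^{-1}),\qquad\sigma_\ell(d)=\delta_\ell(d)\leg{d/\ell}\ell .
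\]
Extend them multiplicatively to odd square-free subscripts, and write $[\phi]=\phi(d)\phi(d')$. By quadratic reciprocity, $\chi^*(\ell)=[\sigma_\ell]$ for $\ell\mid g$, and $\chi(h)=\bigl[\leg{\cdot}{h_0}\bigr]$, where $h_0$ is the odd part of $h$. Checking the three cases gives
\[
\kappa_\ell=(1-\ell^{-1-2u})+\ell^{-2u}[\rho_\ell]+\ell^{-3u}[\ell^{1/2}\sigma_\ell]-(1-\ell^{-2u})[\delta_\ell]-\ell^{-u}[\sigma_\ell].
\]
If $\chi(h)\neq0$, then $\kappa_\ell=1$ for $\ell\mid2h$. Expanding the other factors, we find for $\re u>0$ that
\begin{equation}\label{expand}
P(u)\prod_\ell\kappa_\ell(u)=\frac1{\zeta(1+2u)}\sum_{h\le K}\ \sum_{r,t,a_1,a_2}\frac{c(u)}{(hr^2t^3)^u}\,[e_{h,r,t}\,\delta_{a_1}\sigma_{a_2}],
\qquad e_{h,r,t}=\leg{\cdot}{h_0}\rho_r\,t^{1/2}\sigma_t .
\end{equation}
The five indices are square-free and pairwise coprime, and the last four are odd. With $n=2hrta_1a_2$, the coefficient is
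\[
c(u)=\prod_{\ell\mid n}(1-\ell^{-1-2u})^{-1}\prod_{\ell\mid a_1}(\ell^{-2u}-1)\prod_{\ell\mid a_2}(-\ell^{-u}),
\qquad |c(u)|\le2^{\omega(a_1)}\frac n{\varphi(n)} .
\]

On $\re u=\eps$, the sum of the absolute values of the terms in \eqref{expand} is $O(KgX^\eps)$. So the terms with $rt>X^{1/10}$ contribute to \eqref{dualT} at most
\[
O\Bigl(\frac yXH^{1/4}Kg\,X^{-1/20+2\eps}\Bigr)=O\Bigl(\frac yX\,g\,X^{-1/50}\Bigr).
\]
This is acceptable by Schur's test, since $\sum_{d'}(d,d')\ll X\tau(d)$. We discard these terms. The remaining expression is trivially $O(y)$ when $d=d'$, so we may sum it over all pairs $(d,d')$.

We then move the contour to $\re u=1/\log X$. On this line $H^u\ll1$ and $\int|\Phi(u)/\zeta(1+2u)|\,|du|\ll1$; also $n/\varphi(n)\ll\cL$. By the Cauchy--Schwarz inequality, it is enough to prove
\begin{equation}\label{bessel}
\sum_{a_1,a_2}2^{\omega(a_1)}\sum_{\substack{h\le K\\ rt\le X^{1/10}}}\Bigl|\sum_d\beta_d\,(e_{h,r,t}\delta_{a_1}\sigma_{a_2})(d)\Bigr|^2\ll\cL^3X\sum_d|\beta_d|^2
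\end{equation}
for any $(\beta_d)$ with the same support as $(b_d)$.

\emph{Step 3: orthogonality.} The functions $1$, $\leg\cdot\ell$, $\rho_\ell$ and $\ell^{1/2}\sigma_\ell$ are pairwise orthogonal on $\Z/\ell^2\Z$ and have mean square at most $1$. By the Chinese remainder theorem, the same is true of the distinct functions $e_{h,r,t}$ over a common period. Each of them arises from at most two triples.

Fix $a_1,a_2$ and put $a=a_1a_2$ and $B=X^{3/25}$, so that $hrt\le B$. There are $O(B^2)$ triples. Each $e_{h,r,t}$ is bounded by $B^{1/2}$ and has period at most $B^2$ and prime to $a$. Hence, on the multiples of $a$ in $(X,2X]$, their Gram matrix has norm $O(X/a+B^7)$. The left side of \eqref{bessel} is therefore
\[
\ll\sum_d|\beta_d|^2\sum_{a\mid d}3^{\omega(a)}\Bigl(\frac Xa+X^{21/25}\Bigr)\ll\cL^3X\sum_d|\beta_d|^2 .\qedhere
\]
\end{proof}

\section{Averages of central values and derivatives}

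The goal of this section is the following theorem, in which no $p$-adic property of $\cF$ is used.

\begin{theorem}\label{thm:moment}
Let $\cF$ be an admissible set of type $j$ consisting of $M$ good forms, and let $\eps>0$. For all but $O(X(\log X)^{-1-j+\eps})$ of the $D\in\cD(X)$ with $w\chi_D(-N)=(-1)^j$, we have
\[
\frac1M\sum_{f\in\cF}L^{(j)}(f\otimes\chi_D,k_f/2)\ge(\log X)^{j-\eps}.
\]
\end{theorem}

\subsection{The approximate functional equation}
Put
\[
G_f(s)=\Bigl(\frac{\sqrt{N_f}}{2\pi}\Bigr)^s\frac{\Gamma(k_f/2+s)}{\Gamma(k_f/2)}e^{s^2},\qquad
V_f(x)=\frac1{2\pi i}\int_{(2)}G_f(s)x^{-s}\frac{ds}{s^{j+1}} .
\]
Since $k_f\sqrt{N_f}\asymp Q$, we have
\begin{equation}\label{G}
G_f(\sigma+it)\ll Q^\sigma e^{-t^2}\quad(-\tfrac14\le\sigma\le2),\qquad G_f'(0)=\log Q+O(1).
\end{equation}
For every $D\in\cD(X)$ define
\[
F(D)=\frac2M\sum_{f\in\cF}\sum_{n\ge1}\frac{\lambda_f(n)\chi_D(n)}{\sqrt n}V_f\Bigl(\frac n{|D|}\Bigr).
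\]
The form $f\otimes\chi_D$ has level $N_fD^2$ and root number $w\chi_D(-N)$. When this is $(-1)^j$, the functional equation shows that $F(D)$ is the average in Theorem \ref{thm:moment}.

Factor $n=um$, where $m=m(n)$ is the product of the primes $\ell\nmid2Np$ that divide $n$ exactly once. Then $(u,m)=1$, and $u$ is square-full away from $2Np$. Summing over all such $u$,
\begin{equation}\label{u}
\sum_u\frac{\tau(u)}u\ll1,\qquad\sum_u\frac{\tau(u)}{u^{1/2+1/\log X}}\ll(\log X)^3 .
\end{equation}
Let $J=\lfloor\cL^2\rfloor$, so that $z^J\le X^{1/20}$. Write $F=F_1+F_2+F_3$, where:
\begin{itemize}
\item $F_1$ contains the terms with $m>X^{1/20}$;
\item $F_3$ contains the terms with $m$ smooth and $\omega(m)\le J$;
\item $F_2$ contains the remaining terms.
\end{itemize}

\subsection{The error terms}

\begin{lemma}\label{lem:F1}
$\|F_1\|\ll\cL^C(Q/M)^{1/2}+X^{-\eta/4}$.
\end{lemma}

\begin{proof}
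For $y\ge X^{1/20}$, let $\beta(y)$ be the supremum of
\[
\Bigl\|\sum_{m\sim y}\alpha(m)a(m)\chi_D(m)m^{-1/2}\Bigr\|
\]
over all $a$ as in Lemma \ref{lem:coeff} and all $|\alpha|\le1$ supported on square-free integers prime to $2Np$. There are three ranges.
\begin{itemize}
\item If $y\le X$, then \eqref{HB} and Lemma \ref{lem:coeff}(2) give $\beta(y)^2\ll X^\eps y^{-1/4}$.
\item If $X\le y\le X^{2-3\eta}$, then \eqref{HB} and Lemma \ref{lem:coeff}(1) give $\beta(y)^2\ll X^{1-3\eta+\eps}/M\ll X^{-\eta+\eps}$.
\item If $y\ge X^{2-3\eta}$, then the dual of Proposition \ref{prop:quadratic} and Lemma \ref{lem:coeff}(1) give $\beta(y)^2\ll\cL^{13}y/XM$.
\end{itemize}
In all cases
\begin{equation}\label{beta}
\beta(y)\ll X^{-\eta/3}\mathbf 1_{y\le X^2}+\cL^7(y/XM)^{1/2}.
\end{equation}

Fix $u$ and a dyadic block $m\sim y$, and put $\Delta=uy/QX$. If $\Delta\ge1$, use the integral defining $V_f(um/|D|)$ as it stands. If $\Delta<1$, move it to $\re s=-1/4$. The residue is $1$ for $j=0$, and for $j=1$ it is
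\[
(G_f'(0)-\log Q)+\log(|D|/X)+\log(QX/um).
\]
By \eqref{G}, in either case $V_f(um/|D|)$ is an integral of products of a function of $f$, a function of $m$ and a function of $D$, each bounded by $1$, against a measure of total mass
\[
\ll\mathfrak m(\Delta):=(1+|\log\Delta|)\min(1,\Delta^{-2}).
\]
We absorb $\lambda_f(u)/\tau(u)$ into $c_f$ and the condition $(u,m)=1$ into $\alpha$. This gives
\[
\|F_1\|\ll\sum_u\frac{\tau(u)}{\sqrt u}\sum_{y\text{ dyadic}}\mathfrak m(\Delta)\beta(y).
\]
By \eqref{u}, the first term of \eqref{beta} contributes $O(X^{-\eta/3}(\log X)^C)$. The second contributes
\[
\cL^7\Bigl(\frac QM\Bigr)^{1/2}\sum_u\frac{\tau(u)}u\sum_{y\text{ dyadic}}\mathfrak m(\Delta)\Delta^{1/2}\ll\cL^7\Bigl(\frac QM\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:F2}
$\|F_2\|$ is negligible.
\end{lemma}

\begin{proof}
Write $V_f$ as an integral on $\re s=1/\log X$, and apply the triangle inequality in $s$ and $u$. By \eqref{G}, \eqref{u} and \eqref{classical}, it suffices to show that $\sum|a(m)|^2/m$ is negligible, uniformly for $a$ as in Lemma \ref{lem:coeff}, where $m$ runs over the values occurring in $F_2$.

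The smooth $m$ have $\omega(m)>J$, and they contribute at most $2^{-J}\prod_{\ell\le z}(1+8/\ell)$. Any other $m$ is $m_1v$ with $m_1$ smooth and $v>z$ rough. Apply Lemma \ref{lem:coeff}(2) in the variable $v$, with coefficients $c_f\lambda_f(m_1)/\tau(m_1)$. These $m$ contribute $O(z^{-1/4}\prod_{\ell\le z}(1+4/\ell))$. Both bounds are negligible.
\end{proof}

\subsection{The main term}
Define
\[
A_f(s,D)=\sum_{\substack{n\text{ smooth}\\ \omega(m(n))\le J}}\frac{\lambda_f(n)\chi_D(n)}{n^{1/2+s}},\qquad
A(D)=\frac1M\sum_{f\in\cF}A_f(0,D).
\]
The triangle inequality in $u$ and \eqref{classical} bound $\|A_f(s,\cdot)\|$ by $O(\prod_{\ell\le z}(1+C/\ell))$ for $\re s\ge-1/\log z$. With Cauchy's formula, this gives
\begin{equation}\label{A}
\|A_f(s,\cdot)\|\ll\cL^C\quad(\re s\ge-1/\log z),\qquad\|A_f'(0,\cdot)\|\ll\cL^C .
\end{equation}

\begin{lemma}\label{lem:F3}
The norm of $F_3-2(\log QX)^jA$ is negligible if $j=0$, and is $O(\cL^C)$ if $j=1$.
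\end{lemma}

\begin{proof}
The integers occurring in $F_3$ are the products of an integer occurring in $A_f$ and a rough square-full integer. Hence
\[
F_3(D)=\frac2M\sum_f\frac1{2\pi i}\int_{(1/\log X)}G_f(s)|D|^sA_f(s,D)B_f(s,D)\frac{ds}{s^{j+1}},
\]
where
\[
B_f(s,D)=\prod_{\ell>z}\Bigl(1+\sum_{e\ge2}\frac{\lambda_f(\ell^e)\chi_D(\ell)^e}{\ell^{e(1/2+s)}}\Bigr)
=\exp\Bigl(\sum_{\ell>z}\frac{\lambda_f(\ell^2)}{\ell^{1+2s}}+O(z^{-1/2})\Bigr).
\]
On the contour $B_f\ll(\log X)^3$, and by \eqref{good} the difference $B_f-1$ is negligible for $|\im s|\le\log X$. By \eqref{G} and \eqref{A}, replacing $B_f$ by $1$ causes an error of negligible norm.

Now move the contour to $\re s=-1/\log z$. The new integral has norm $O(\cL^CX^{-1/\log z})$, which is negligible. The residue at $0$ is $A_f(0,D)$ if $j=0$, and
\[
A_f(0,D)\bigl(\log QX+O(1)\bigr)+A_f'(0,D)
\]
if $j=1$. We conclude by \eqref{A}.
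\end{proof}

\begin{lemma}\label{lem:positive}
Let $\eps>0$. Outside a negligible proportion of $\cD(X)$, we have $A(D)\ge\frac12(\log X)^{-2\eps}$.
\end{lemma}

\begin{proof}
Put
\[
P_f(D)=\sum_{\ell\le z,\ \ell\nmid2Np}\frac{\lambda_f(\ell)\chi_D(\ell)}{\sqrt\ell},\qquad
E_f(t)=\sum_{n\text{ smooth}}t^{\omega(m(n))}\frac{\lambda_f(n)\chi_D(n)}{\sqrt n}.
\]
The polynomial $E_f(t)$ is an Euler product. For $|t|\le2$, its factor at $\ell\nmid2Np$ is $1+t\lambda_f(\ell)\chi_D(\ell)\ell^{-1/2}+O(1/\ell)$, and the other factors are bounded. At $t=1$ all factors are local $L$-factors at the centre, hence positive. Thus
\[
E_f(1)\ge\cL^{-C}e^{P_f(D)},\qquad\max_{|t|=2}|E_f(t)|\le\cL^Ce^{2|P_f(D)|}.
\]
Now $A_f(0,D)$ is the sum of the coefficients of $E_f$ of degree at most $J$. By Cauchy's estimate, $|A_f(0,D)-E_f(1)|\le2^{-J}\cL^Ce^{2|P_f(D)|}$. Let $\mathcal B_f$ be the set of $D$ with $|P_f(D)|>\eps\cL$. For $D\notin\mathcal B_f$ and large $X$, it follows that $A_f(0,D)\ge(\log X)^{-2\eps}$. Therefore
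\begin{equation}\label{lower}
A(D)\ge(\log X)^{-2\eps}-\frac1M\sum_f\bigl(1+|A_f(0,D)|\bigr)\mathbf 1_{\mathcal B_f}(D).
\end{equation}

Let $r=\lfloor\cL^{3/2}\rfloor$. Extend the sum of $P_f(D)^{2r}$ to all integers $|D|\le2X$, and expand the power. The products of primes that are not squares contribute $X^{o(1)}$ in total, because $z^r=X^{o(1)}$. The squares contribute $O(X(8r\sum_{\ell\le z}1/\ell)^r)$. Hence
\[
\frac{\#\mathcal B_f}X\ll\Bigl(\frac{Cr\log\cL}{\eps^2\cL^2}\Bigr)^r\ll e^{-r},
\]
which is negligible. By \eqref{A} and the Cauchy--Schwarz inequality, the last term of \eqref{lower} has negligible mean over $\cD(X)$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
We have $Q/M\ll(\log X)^{j-1}$. So Lemmas \ref{lem:F1}, \ref{lem:F2} and \ref{lem:F3} give
\[
\|F-2(\log QX)^jA\|^2\ll\cL^C(\log X)^{j-1}.
\]
By Chebyshev's inequality, this difference exceeds $\frac12(\log X)^{j-2\eps}$ in absolute value for only $O(X(\log X)^{-1-j+5\eps})$ discriminants. Away from these and the exceptions in Lemma \ref{lem:positive}, we have $F(D)\ge\frac12(\log X)^{j-2\eps}$. It remains to replace $\eps$ by $\eps/5$.
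\end{proof}

\section{Arithmetic applications}

\subsection{Specializations of analytic rank one}
By \cite[Theorem 1.1]{MV}, there is an absolute $\delta_0>0$ such that $L(1/2,\pi)\ll C(\pi)^{1/4-\delta_0}$ for every unitary cuspidal representation $\pi$ of $\mathrm{GL}_2$ over $\Q$ of analytic conductor $C(\pi)$. We now fix $\eta=\min(\delta_0/2,1/300)$.

\begin{theorem}\label{thm:simple}
Let $\mathbf f$ be a Hida family as in \S\ref{sec:Hida}, let $k\ge2$ be even, and let $\eps>0$. For all but $O_{\mathbf f,k,\eps}(X/(\log X)^{2-\eps})$ of the fundamental discriminants $|D|\le X$ prime to $2Np$ with $w_D=-1$, the inequality
\[
L'(f_\nu^\dagger\otimes\chi_D,k_\nu/2)>0
\]
holds:
\begin{enumerate}
\item for at least $|D|^\eta$ arithmetic morphisms $\nu$ of trivial character and distinct weights greater than $2$;
\item for at least $|D|^\eta$ arithmetic morphisms $\nu$ of weight $k$ and non-trivial wild character.
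\end{enumerate}
Each of these forms has analytic rank exactly one.
\end{theorem}

\begin{proof}
It suffices to treat $\cD(X)$ for large $X$. For (1), choose one $\nu$ for each signature $(k',1)$ with $k'\equiv2i\bmod2(p-1)$ and $Q/p\le k'\le Q$. For (2), take $n$ with $Q/p\le kp^n\le Q$, and choose one $\nu$ for each signature $(k,\psi)$ with $\psi$ of conductor $p^n$. By \S\ref{sec:Hida}, in each case the forms $f_\nu^\dagger$ make up an admissible set of type $1$. By Lemma \ref{lem:good}, so do the good forms among them; call this set $\cF$. Outside the stated exceptional set, Theorem \ref{thm:moment} gives
\[
\sum_{f\in\cF}L'(f\otimes\chi_D,k_f/2)\gg Q .
\]

The forms $f\otimes\chi_D$ have analytic conductor $O(X^4)$. Apply the bound of \cite{MV} to their twists by $|\cdot|^{it}$. With the Phragm\'en--Lindel\"of principle, the functional equation and Cauchy's formula, it gives $L'(f\otimes\chi_D,k_f/2)\ll X^{1-3\delta_0}$. So the number of positive terms is $\gg X^{3\delta_0-2\eta}\ge X^{4\eta}$, which exceeds $|D|^\eta$ for large $X$. The last assertion holds because the root number is $-1$.
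\end{proof}

\begin{remark}
Let $g$ be one of these forms, of weight greater than $2$. By \cite{FH}, there are infinitely many imaginary quadratic fields $K$ of odd discriminant, in which all primes dividing the level of $g$ split, such that $L(g\otimes\chi_K,k_g/2)\neq0$. For such $K$, Zhang's formula \cite{Zhang} shows that the $g$-component of the Heegner cycle has non-zero height.
\end{remark}

\begin{remark}
The proof of (1) only uses that there is a newform of level $N$ and root number $w$ in each large weight of an arithmetic progression. It therefore applies to Coleman families as well.
\end{remark}

\subsection{Generic ranks}\label{sec:generic}
From now on Assumption \ref{ass} is in force.

\begin{definition}
A family with generic root number $(-1)^j$, where $j\in\{0,1\}$, has \emph{minimal generic rank} if:
\begin{enumerate}
\item $L^{(j)}(f_\nu^\dagger,k_\nu/2)\ne0$ for all but finitely many $\nu$ of even weight if $j=0$, and of weight two if $j=1$;
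\item $\rank_\I\widetilde H^1_f(\Q,\T)=j$, and $\dim H^1_f(\Q,V_\nu^\dagger)=j$ for all but finitely many $\nu$ of even weight.
\end{enumerate}
\end{definition}

We recall the following criterion; see \cite[Theorems 7 and 8]{Howard-MA} and \cite[\S3.4]{Howard-Inv}. For $j=0$ it comes from the Mazur--Kitagawa $p$-adic $L$-function and Kato's theorem \cite[Theorem 14.2]{Kato}. For $j=1$ it comes from the Euler system of big Heegner points and a Gross--Zagier formula.

\begin{proposition}[Howard]\label{prop:Howard}
A family with generic root number $(-1)^j$ has minimal generic rank if $L^{(j)}(f_\nu^\dagger,k_\nu/2)\neq0$ for one $\nu$ of non-trivial wild character, whose weight is even if $j=0$ and two if $j=1$.
\end{proposition}

\begin{theorem}\label{thm:generic}
Let $j\in\{0,1\}$ and $\eps>0$. The family $\mathbf f\otimes\chi_D$ has minimal generic rank for all but $O_{\mathbf f,\eps}(X/(\log X)^{1+j-\eps})$ of the fundamental discriminants $|D|\le X$ prime to $2Np$ with $w_D=(-1)^j$.
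\end{theorem}

\begin{proof}
For $j=1$, apply Theorem \ref{thm:simple}(2) with $k=2$, and then Proposition \ref{prop:Howard}.

For $j=0$ we vary the weight and the character together. Choose one $\nu$ for each signature $(k,\psi)$ such that $k$ is even, $\psi$ has conductor $p^n$, and
\[
p^2\le p^n\le X^{\eta/2},\qquad Q/p\le kp^n\le Q .
\]
Each $n$ gives $\asymp p^n$ characters and $\asymp Q/p^n$ weights, and there are $\asymp\log X$ values of $n$. By \S\ref{sec:Hida}, the forms $f_\nu^\dagger$ make up an admissible set of type $0$. By Lemma \ref{lem:good} and Theorem \ref{thm:moment}, for all but $O(X(\log X)^{-1+\eps})$ of the $D\in\cD(X)$ with $w_D=1$, one of these forms has non-zero twisted central value. We apply Proposition \ref{prop:Howard} and sum over dyadic ranges.
\end{proof}

\subsection{Selmer groups over $K$ and big Heegner points}\label{sec:Heegner}
Let $K$ be an imaginary quadratic field of discriminant $D<-4$ prime to $2Np$. The generalized Heegner hypothesis of \cite{LV,LMW} implies $\chi_D(-N)=-1$. When all primes dividing $N$ split in $K$, let $\mathfrak Z_K\in\widetilde H^1_f(K,\T)$ be the corestriction to $K$ of the big Heegner point of conductor $1$. Howard conjectures that $\mathfrak Z_K$ is not $\I$-torsion \cite[Conjecture 3.4.1]{Howard-Inv}. He proves in \cite{Howard-MA} that this holds if $L'(f_\nu^\dagger/K,1)\ne0$ for one $\nu$ of weight two and non-trivial wild character.

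\begin{corollary}\label{cor:K}
Suppose that $\mathbf f$ has minimal generic rank, as is the case for almost all quadratic twists of any given family. For all but $O_{\mathbf f,\eps}(X/(\log X)^{1-\eps})$ of the fields $K$ as above with $|D|\le X$ and $\chi_D(-N)=-1$:
\begin{enumerate}
\item $\rank_\I\widetilde H^1_f(K,\T)=1$, and $\dim H^1_f(K,V_\nu^\dagger)=1$ for all but finitely many $\nu$ of even weight;
\item if all primes dividing $N$ split in $K$, then $\mathfrak Z_K$ is not $\I$-torsion.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:generic}, we may assume that $\mathbf f\otimes\chi_D$ has minimal generic rank too. The two families have opposite generic root numbers. Since $p$ is odd, each Selmer group over $K$ is the direct sum of the corresponding groups over $\Q$ for $\mathbf f$ and $\mathbf f\otimes\chi_D$. This proves (1). For all but finitely many $\nu$ of weight two, the product
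\[
L(f_\nu^\dagger/K,s)=L(f_\nu^\dagger,s)\,L(f_\nu^\dagger\otimes\chi_D,s)
\]
has a simple zero at $s=1$, and (2) follows from Howard's theorem.
\end{proof}

\begin{thebibliography}{KMSS24}

\bibitem[Bon70]{Bonami} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier \textbf{20} (1970).

\bibitem[BTZ22]{BTZ} F. Brumley, J. Thorner and A. Zaman, \emph{Zeros of Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[DI82]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982).

\bibitem[FH95]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995).

\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup. \textbf{11} (1978).

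\bibitem[Gre83]{Gr83} R. Greenberg, \emph{On the Birch and Swinnerton-Dyer conjecture}, Invent. Math. \textbf{72} (1983).

\bibitem[Gre94]{Gr94} R. Greenberg, \emph{Elliptic curves and $p$-adic deformations}, in: Elliptic curves and related topics, CRM Proc. Lecture Notes \textbf{4} (1994).

\bibitem[HB95]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995).

\bibitem[How07a]{Howard-Inv} B. Howard, \emph{Variation of Heegner points in Hida families}, Invent. Math. \textbf{167} (2007).

\bibitem[How07b]{Howard-MA} B. Howard, \emph{Central derivatives of $L$-functions in Hida families}, Math. Ann. \textbf{339} (2007).

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloq. Publ. \textbf{53} (2004).

\bibitem[Kat04]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

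\bibitem[KMSS24]{KMSS} S. Kumar, K. Mallesham, P. Sharma and S. K. Singh, \emph{Moments of derivatives of modular $L$-functions}, Q. J. Math. \textbf{75} (2024).

\bibitem[Li24]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{237} (2024).

\bibitem[LMW25]{LMW} M. Longo, P. Magrone and E. R. Walchek, \emph{Quaternionic families of Heegner points and $p$-adic $L$-functions}, arXiv preprint (2025).

\bibitem[LV11]{LV} M. Longo and S. Vigni, \emph{Quaternion algebras, Heegner points and the arithmetic of Hida families}, Manuscripta Math. \textbf{135} (2011).

\bibitem[MV10]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[Nek06]{Nekovar} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[OS98]{OS} K. Ono and C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{134} (1998).

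\bibitem[Ram00]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. \textbf{152} (2000).

\bibitem[Roh84]{Rohrlich} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem[Smi25]{Smith} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv preprint (2025).

\bibitem[Vig26]{Vigni} S. Vigni, \emph{Analytic rank one propagation in Hida families}, arXiv:2608.13145.

\bibitem[Xue26]{Xue} H. Xue, \emph{Proportion of Hecke eigenforms with nonzero central $L$-values II}, arXiv:2612.44072.

\bibitem[Zha97]{Zhang} S.-W. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. \textbf{130} (1997).

\end{thebibliography}

\end{document}
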